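\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\Conf}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\wt}{\mathrm{wt}}

\begin{document}

\title{Universality of the fusion Kostka polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The fusion product attaches $q$-analogues of Littlewood-Richardson
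coefficients to any sequence of partitions placed at distinct points of
$\C$. For rectangles these are the generalized Kostka polynomials. Feigin and
Loktev conjectured that they never depend on the points. We show that they
depend on the points in every way that their definition permits. A function of
$n$ points is an integer combination of their coefficients, with further
factors placed at arbitrary points, if and only if it is integer valued,
constructible over $\Q$, and invariant under affine maps. Consequently the
polynomials determine the points up to affine maps and field isomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

Let $V_\la$ be the irreducible $\mathfrak{gl}_N$-module of highest weight
$\la$, and let $R=(R_1,\dots,R_r)$ be a sequence of partitions with at most
$N$ parts. The multiplicity of $V_\la$ in
\begin{equation*}
  V_R=V_{R_1}\otimes V_{R_2}\otimes\dotsm\otimes V_{R_r}
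\end{equation*}
is a Littlewood-Richardson coefficient. When the $R_a$ are rectangles it has a
$q$-analogue $\tK_{\la;R}(q)$, which comes from modules supported on closures
of nilpotent orbits \cite{SW}. Kirillov and Shimozono \cite{KS} conjectured
that this polynomial counts rigged configurations, and this was proved in
\cite{KSS}.

Feigin and Loktev \cite{FL} proposed an extension to arbitrary partitions. A
sequence $z=(z_1,\dots,z_r)$ of distinct complex numbers defines a filtration
of $V_R$, whose associated graded module is the \textit{fusion product}. We
write $\tK_{\la;R}(q;z)$ for its graded multiplicities and call them
\textit{fusion Kostka polynomials}. Feigin and Loktev conjectured that the
fusion product is independent of $z$ \cite[Conjecture 1.8]{FL}, and proved this
for irreducible $\mathfrak{sl}_2$-modules. For rectangles the conjecture holds
and one recovers $\tK_{\la;R}(q)$ \cite{Ke} \cite{AK}. It holds more generally
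for Kirillov-Reshetikhin modules \cite{DK} \cite{Na}. The recent paper
\cite{KM} surveys the known cases and records the general question as open.

The definition imposes two restrictions on the way a coefficient of
$\tK_{\la;R}(q;z)$ can vary with $z$. It is unchanged by the substitution
$z_a\mapsto cz_a+b$, and its level sets are given by polynomial equations and
inequations over $\Q$. Our main result, Theorem \ref{main}, is that there are
no others. Every integer valued constructible function of $z_1,\dots,z_n$ with
these two properties is an integer combination of coefficients of the
polynomials $\tK_{\la;R}(q;z)$, for a single sequence $R$ of length $r\ge n$.
The identity holds wherever the remaining points $z_{n+1},\dots,z_r$ are
placed.

The conjecture is therefore false, and the theorem says exactly how much of it
survives. Two infinite sequences of points give the same polynomials for all
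$R$ only when they differ by an affine map and a field isomorphism. Every
algebraic value of $(z_3-z_1)/(z_2-z_1)$ is exceptional for some $R$. In
particular no fixed sequence of integers, however rapidly increasing, gives the
generic polynomials for all $R$. The result belongs with the universality
theorems of Mn\"ev \cite{Mn}, and of Vakil \cite{Va} for moduli spaces, but the
proof does not use them. Both $N$ and $r$ grow with the function to be
represented, and we make no claim for a fixed $N$ or for $r=n$.

The proof has two parts. We first show that adding suitable large factors to a
fusion product has the effect of replacing the other factors by toric
degenerations. These degenerations are due to Fang, Feigin, Fourier, and Makhlin
\cite{FFFM}, and rest on the polytopes of Feigin, Fourier, and Littelmann
\cite{FFL}. The graded character then records the Hilbert series of certain
finite sets of points, in the spirit of the description of the Kostka-Foulkes
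polynomials by Garsia and Procesi \cite{GP}. We then find, among the
alternating functions on these sets, the rank of an arbitrary matrix of integer
linear forms in the differences $z_a-z_b$.

Section \ref{def sec} defines the polynomials and states the theorem and its
consequences. Sections \ref{aux sec} and \ref{pattern sec} carry out the
reduction to finite sets. Section \ref{circuit sec} introduces combinatorial
objects called circuits and realizes them inside these sets. Section
\ref{matrix sec} turns matrices into circuits and finishes the proof. A lemma
on leading terms is proved in the appendix.

\section{Definition and properties of $\tK_{\la;R}(q;z)$}
\label{def sec}

\subsection{The fusion filtration}
Write $[n]=\{1,\dots,n\}$, and let $\Conf_r\subset\C^r$ be the set of
sequences with distinct entries. Let $\g=\mathfrak{gl}_N$, and let $\n$ be the
subalgebra of strictly lower triangular matrices. A \textit{root} is a pair
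$\al=(i,j)$ with $1\le i<j\le N$, and $\Phi$ is the set of roots. The matrix
units $f_\al=E_{ji}$ form a basis of $\n$. We identify $(i,j)$ with the weight
$\epsilon_i-\epsilon_j$. Partitions are written with $N$ parts, so that $N$ is
part of the data $R$. Let $v_\la$ be a highest weight vector of $V_\la$, and
put $v_R=v_{R_1}\otimes\dotsm\otimes v_{R_r}$.

Given $z\in\Conf_r$, the current algebra $\g[t]=\g\otimes\C[t]$ acts on $V_R$,
the element $x\otimes g(t)$ acting on the $a$-th factor as $g(z_a)x$. Let $F_d$
be the span of the vectors $x_1\dotsm x_kv_R$ with $x_i\in\g[t]$ and
$\sum_i\deg x_i\le d$. Each $F_d$ is a $\g$-submodule. By the
Poincar\'e-Birkhoff-Witt (PBW) theorem it is enough to use $x_i\in\n[t]$. By
interpolation, $F_d=V_R$ once $d$ exceeds a bound independent of $z$. Define
\begin{equation*}
  \tK_{\la;R}(q;z)=\sum_{d\ge0}q^d\,[F_d/F_{d-1}:V_\la].
\end{equation*}
The graded character of the fusion product $\bigoplus_dF_d/F_{d-1}$ is
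\begin{equation*}
  \ch(R;z)=\sum_\la\tK_{\la;R}(q;z)\,s_\la(x_1,\dots,x_N).
\end{equation*}

The coefficient of $q^d$ in $\tK_{\la;R}(q;z)$ is a function
$\Conf_r\rightarrow\Z$. Let $\FF(R)$ be the group of integer combinations of
these functions, as $\la$ and $d$ vary. It contains every coefficient of
$\ch(R;z)$. It also contains the constants, since
$F_0\cong V_{R_1+\dots+R_r}$.

\subsection{Special cases}
The conjecture of \cite{FL} would imply that $\FF(R)$ consists of the constants
alone. This is true in the following cases.
\begin{enumerate}
\item $r\le2$, by Proposition \ref{necessary} below.
\item $N=2$ \cite{FL}.
\item Each $R_a$ is a rectangle. Then $\tK_{\la;R}(q;z)$ is the cocharge
generating function of the rigged configurations of type $(\la;R)$ \cite{AK}.
For single rows it is the cocharge Kostka-Foulkes polynomial.
\end{enumerate}

\subsection{Affine symmetry and constructibility}
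For $z\in\Conf_n$ with $n\ge2$, put
\begin{equation*}
  \zeta_a=\frac{z_a-z_1}{z_2-z_1}\qquad(a\ge3).
\end{equation*}
Say that $\varphi:\Conf_n\rightarrow\Z$ is \textit{definable} if it is an
integer combination of indicator functions of sets of the form
\begin{equation}\label{closed}
  \{z\mid P_1(\zeta)=\dots=P_k(\zeta)=0\},\qquad
  P_j\in\Z[\zeta_3,\dots,\zeta_n].
\end{equation}
Equivalently, $\varphi$ takes finitely many values, its level sets are
constructible over $\Q$, and it is invariant under $z_a\mapsto cz_a+b$ for
$c\ne0$.

\begin{prop}\label{necessary}
Every function in $\FF(R)$ is definable.
\end{prop}
\begin{proof}
The substitution $t\mapsto ct+b$ preserves degrees, which gives the invariance.
In a rational basis of $V_R$, the subspace $F_d$ is spanned by vectors with
coordinates in $\Q[z]$. The projection onto the $\la$-isotypic component is
defined over $\Q$. Hence $[F_d:V_\la]\dim V_\la$ is the rank of a matrix with
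entries in $\Q[z]$.
\end{proof}

All these ranks are maximal on a nonempty open set defined over $\Q$. The value
of $\tK_{\la;R}(q;z)$ on this set is called \textit{generic}.

\subsection{Universality}

\begin{thm}\label{main}
Let $n\ge2$. For a function $\varphi:\Conf_n\rightarrow\Z$ the following are
equivalent.
\begin{enumerate}
\item $\varphi$ is definable.
\item There are a sequence of partitions $R=(R_1,\dots,R_r)$ with $r\ge n$, and
integers $c_{\la,d}$, such that for every $z\in\Conf_r$,
\begin{equation*}
  \varphi(z_1,\dots,z_n)=\sum_{\la,d}c_{\la,d}\,[q^d]\,\tK_{\la;R}(q;z).
\end{equation*}
\end{enumerate}
\end{thm}

That (2) implies (1) follows from Proposition \ref{necessary}, because a
projection of a constructible set is constructible. The converse occupies the
rest of the paper.

\begin{ex}\label{running}
Our running example has $n=3$, with $\varphi$ the indicator function of
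$\zeta_3^2-\zeta_3+1=0$. The theorem produces a fusion product whose graded
character tells whether $z_1,z_2,z_3$ are the vertices of an equilateral
triangle.
\end{ex}

\subsection{Recovering the points}
If $z$ is an infinite sequence, $\tK_{\la;R}(q;z)$ is formed from its first $r$
terms.

\begin{cor}\label{recover}
Let $z$ and $z'$ be infinite sequences of distinct complex numbers. Then
$\tK_{\la;R}(q;z)=\tK_{\la;R}(q;z')$ for all $N$, $\la$, and $R$ if and only if
there is an isomorphism of fields
\begin{equation*}
  \Q(\zeta_3,\zeta_4,\dotsc)\rightarrow\Q(\zeta'_3,\zeta'_4,\dotsc),
  \qquad\zeta_a\mapsto\zeta'_a.
\end{equation*}
In particular, $z$ gives the generic polynomial for all $\la$ and $R$ if and
only if $\zeta_3,\zeta_4,\dotsc$ are algebraically independent over $\Q$.
\end{cor}
\begin{proof}
The isomorphism exists exactly when $z$ and $z'$ lie in the same sets
\eqref{closed}. Now apply Proposition \ref{necessary} and Theorem \ref{main}.
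For the last assertion take $\zeta'_3,\zeta'_4,\dotsc$ algebraically
independent; such a sequence $z'$ gives the generic polynomials.
\end{proof}

\subsection{Exceptional hypersurfaces}
The theorem also has a consequence for individual polynomials.

\begin{cor}\label{jump}
Let $P\in\Q[\zeta_3,\dots,\zeta_n]$ be irreducible. There are $\la$ and $R$ such
that $\tK_{\la;R}(q;z)$ differs from its generic value at every $z\in\Conf_r$
with $P(\zeta)=0$.
\end{cor}
\begin{proof}
Apply Theorem \ref{main} to the indicator function $\varphi$ of $P=0$. Let
$Z\subset\Conf_r$ be the set where $P(\zeta)=0$, which we may assume nonempty.
It is irreducible over $\Q$, so it has a point $z^\circ$ that lies in no
smaller closed set defined over $\Q$. The generic value of $\varphi$ is $0$ and
its value at $z^\circ$ is $1$. So some multiplicity $[F_d:V_\la]$ is less than
its maximum at $z^\circ$. The set where it is less than its maximum is closed
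and defined over $\Q$, hence contains $Z$.
\end{proof}

\subsection{Other classical types}
Suppose $\mathfrak{sl}_N$ is the derived algebra of a standard Levi subalgebra
of a simple Lie algebra. In a fusion product for the larger algebra, the weight
spaces obtained from the highest weight by subtracting roots of
$\mathfrak{sl}_N$ form the corresponding fusion product for $\mathfrak{sl}_N$.
Thus Theorem \ref{main} and its corollaries also hold for the symplectic and
orthogonal series.

\section{Auxiliary factors}
\label{aux sec}

In this section and the next, $R=(R_1,\dots,R_n)$ is fixed. The \textit{depth}
of a weight of a cyclic module is the height of its difference from the weight
of the cyclic vector. Let $L$ be the largest depth that occurs in $V_R$.

Say that a nonempty set $J\subset[N-1]$ \textit{cuts} the root $(i,j)$ if it
meets the interval $[i,j-1]$. Let $\n_J$ be the subalgebra spanned by the
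$f_\al$ that are not cut by $J$, and put
\begin{equation*}
  M_J=U(\n)/U(\n)\n_J,\qquad \omega_J=\sum_{k\in J}\omega_k,
\end{equation*}
where $\omega_k=(1^k)$. The annihilator of $v_\la$ in $U(\n)$ is the left ideal
generated by the elements $f_{(k,k+1)}^{\la_k-\la_{k+1}+1}$. So there is a
surjection $M_J\rightarrow V_{L\omega_J}$ that is bijective in depths at most
$L$.

Given sets $J_1,\dots,J_e$, extend $R$ to
\begin{equation*}
  R^+=(R_1,\dots,R_n,L\omega_{J_1},\dots,L\omega_{J_e}).
\end{equation*}
Let $(z,w)\in\Conf_{n+e}$. For each root define
\begin{equation}\label{m def}
  g_\al(t)=\prod_{b:\ J_b\text{ cuts }\al}(t-w_b),\qquad m_\al=\deg g_\al.
\end{equation}
Consider the Lie algebra
\begin{equation*}
  \af=\{x\in\n[t]\mid x(w_b)\in\n_{J_b}\text{ for all }b\}
     =\bigoplus_\al f_\al\otimes g_\al\C[t].
\end{equation*}
It acts on $V_R$ through the points $z$. Let $F'_d\subset V_R$ be the span of
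the vectors $x_1\dotsm x_kv_R$ with $x_i\in\af$ and $\sum_i\deg x_i\le d$. This
filtration is exhaustive because $g_\al(z_a)\ne0$. Let $\ch'(z,w)$ be the
graded character of $\bigoplus_dF'_d/F'_{d-1}$.

\begin{lem}\label{aux}
Every coefficient of $\ch'(z,w)$ belongs to $\FF(R^+)$.
\end{lem}
\begin{proof}
Let $M=M_{J_1}\otimes\dotsm\otimes M_{J_e}$, with $\n[t]$ acting through the
points $w$. Its cyclic vector $1$ is killed by $\af$. The elements
$f_\al\otimes t^k$ with $k<m_\al$ span a complement to $\af$ in $\n[t]$. By
interpolation, evaluation at $w$ maps this complement isomorphically onto
$\bigoplus_b\n/\n_{J_b}$. Let $\mathcal B$ be the set of ordered monomials in
these elements. Then
\begin{equation*}
  V_R\otimes M=\bigoplus_{y\in\mathcal B}y\,(V_R\otimes1),
\end{equation*}
and each $y$ is injective on $V_R\otimes1$. Indeed, filter $M$ by the length of
PBW monomials. The associated graded space is the symmetric algebra of
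$\bigoplus_b\n/\n_{J_b}$, the leading terms $\bar y$ of the vectors $y\cdot1$
form a basis of it, and the leading term of $y(v\otimes1)$ is $v\otimes\bar y$.

The elements $f_\al\otimes t^k$ with $k<m_\al$, together with all
$f_\al\otimes g_\al t^k$, form a basis of $\n[t]$ adapted to the filtration by
degree. By the PBW theorem, the $d$-th term of the fusion filtration of
$V_R\otimes M$ is therefore
\begin{equation*}
  \bigoplus_{y\in\mathcal B}y\,(F'_{d-\deg y}\otimes1).
\end{equation*}
The surjection $V_R\otimes M\rightarrow V_{R^+}$ maps this space onto $F_d$,
and is bijective in depths at most $L$. Hence, with
$\omega=\sum_b\omega_{J_b}$, the polynomial $\ch'(z,w)$ is the sum of the terms
of depth at most $L$ in
\begin{equation*}
  x^{-L\omega}\,\ch(R^+;z,w)\prod_\al\prod_{0\le k<m_\al}(1-q^kx^{-\al}).
  \qedhere
\end{equation*}
\end{proof}

\section{Sums of patterns}
\label{pattern sec}

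Order the roots by $(i,j)\le(i',j')$ if $i\le i'$ and $j\le j'$. A
\textit{pattern} for $\la$ is an array $p\in\NN^\Phi$ such that
\begin{equation}\label{chain}
  p_{\al_1}+\dots+p_{\al_k}\le\la_{i_1}-\la_{j_k}
\end{equation}
for every chain $\al_1<\dots<\al_k$, where $\al_l=(i_l,j_l)$. Let $\Pi(\la)$ be
the set of patterns. Each chain extends to a Dyck path from $(i_1,i_1+1)$ to
$(j_k-1,j_k)$, so these inequalities are equivalent to those of \cite{FFL}. The
set $\Pi(\omega_k)$ consists of the indicator functions of the antichains of
roots $(i,j)$ with $i\le k<j$.

\begin{thm}\label{FFL thm}\cite{FFL}
For all partitions $\la$ and $\mu$, we have $|\Pi(\la)|=\dim V_\la$ and
$\Pi(\la+\mu)=\Pi(\la)+\Pi(\mu)$.
\end{thm}

For $u\in\NN^\Phi$ define the finite set
\begin{equation*}
  X_u=\{p=(p^1,\dots,p^n)\mid p^a\in\Pi(R_a),\ p^1+\dots+p^n=u\}.
\end{equation*}
We call the indices $a\in[n]$ \textit{letters}. A point $p\in X_u$ attaches to
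each root $\al$ a multiset of $u_\al$ numbers, in which $z_a$ occurs $p^a_\al$
times. The power sums of these multisets,
\begin{equation*}
  P_{\al,k}(p)=\sum_ap^a_\al z_a^k\qquad(k\ge1),
\end{equation*}
are functions on $X_u$. Give $P_{\al,k}$ degree $k$, and let $G_d(u)$ be the
space of functions on $X_u$ given by polynomials of degree at most $d$ in the
$P_{\al,k}$. Define
\begin{equation*}
  H_u(q;z)=\sum_{d\ge0}q^d\dim G_d(u)/G_{d-1}(u).
\end{equation*}
Any two points of $X_u$ are separated by some $P_{\al,k}$ with $k<n$, and
$|X_u|\le\dim V_R$. So, with $E=n\dim V_R$, the space $G_E(u)$ contains all
functions on $X_u$.

\begin{ex}
Let $N=2$, $R=((1),(1),(1))$, and $u=1$. Then $X_u$ has three points, at which
$P_{\al,k}$ takes the values $z_1^k,z_2^k,z_3^k$. Thus $H_u(q;z)=1+q+q^2$.
\end{ex}

\begin{thm}\label{reduction}
There is an extension $R^+$ of $R$ such that, for every $u$, each coefficient
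of $H_u(q;z_1,\dots,z_n)$ belongs to $\FF(R^+)$.
\end{thm}

The proof needs two lemmas. Say that $m\in\NN^\Phi$ is \textit{strict} if
\begin{equation}\label{strict}
  m_{ij}+m_{i'j'}>m_{ij'}+m_{i'j}\qquad\text{whenever }i<i'\le j<j',
\end{equation}
with the convention $m_{jj}=0$. For $p\in\NN^\Phi$ write
$m\cdot p=\sum_\al m_\al p_\al$ and $\wt(p)=\sum_\al p_\al\al$. Let
$f^{(p)}=\prod_\al f_\al^{p_\al}/p_\al!$, the roots being taken in
lexicographic order from left to right. The first lemma is a form of the toric
degeneration of \cite{FFFM}. It is derived from Theorem \ref{FFL thm} in the
appendix.

\begin{lem}\label{leading}
Let $m$ be strict. Then $V_\la$ has a basis $\{b_p\mid p\in\Pi(\la)\}$, with
$b_p$ of weight $\la-\wt(p)$, such that for every $p\in\NN^\Phi$,
\begin{equation*}
  f^{(p)}v_\la\in b_p+\sum_{m\cdot p'<m\cdot p}\C\,b_{p'}.
\end{equation*}
Here $b_p=0$ for $p\notin\Pi(\la)$.
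\end{lem}

Let $\mathcal U$ be the finite set of $u\in\NN^\Phi$ for which $\wt(u)$ has
height at most $L$. The set $X_u$ is empty unless $u\in\mathcal U$.

\begin{lem}\label{choice}
The sets $J_1,\dots,J_e$ can be chosen so that the array $m$ of \eqref{m def}
is strict, and $|m\cdot u-m\cdot u'|>E$ for all distinct $u,u'\in\mathcal U$.
\end{lem}
\begin{proof}
Let $\chi^J\in\NN^\Phi$ be the indicator function of the roots cut by $J$. If
each nonempty $J$ is used $c_J$ times, then $m=\sum_Jc_J\chi^J$. In
\eqref{strict}, the intervals belonging to the right side are the union and the
intersection of those belonging to the left side. So each $\chi^J$ satisfies
the weak inequality. The set $J=\{i,j'-1\}$ gives $2>1$. Thus $m$ is strict as
soon as all $c_J$ are positive.

The $\chi^J$ span $\Q^\Phi$. Indeed $\chi^{[N-1]}$ is the constant $1$. If $J$
is the complement of an interval, then $1-\chi^J$ is the indicator function of
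the roots whose intervals lie inside that interval. These functions and $1$
form a unitriangular basis. Hence $m\cdot(u-u')$ is a nonzero linear form in
the $c_J$ whenever $u\ne u'$. Choose positive integers $c_J$ at which the
finitely many forms with $u,u'\in\mathcal U$ do not vanish, and multiply them
by $E+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
Choose $R^+$ as in Lemma \ref{choice}. For $p\in X_u$ put
$b_p=b_{p^1}\otimes\dotsm\otimes b_{p^n}$. Let $T_u$ be the span of these
vectors, so that $V_R=\bigoplus_{u\in\mathcal U}T_u$. Let $T_{<u}$ be the sum
of the $T_{u'}$ with $m\cdot u'<m\cdot u$. Identify the functions on $X_u$ with
$T_u$ by
\begin{equation*}
  \psi\mapsto\sum_{p\in X_u}\psi(p)\,c(p)\,b_p,\qquad
  c(p)=\prod_{\al,a}g_\al(z_a)^{p^a_\al}\ne0.
\end{equation*}
We claim that
\begin{equation}\label{window}
  F'_{m\cdot u+d}=T_{<u}\oplus G_d(u)\qquad
  \text{for $u\in\mathcal U$ and $-1\le d\le E$.}
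\end{equation}

By the PBW theorem, each $F'_d$ is spanned by those of the vectors
\begin{equation}\label{monomial}
  \prod_\al\prod_{i=1}^{u_\al}\bigl(f_\al\otimes g_\al t^{k_{\al,i}}\bigr)\,v_R
\end{equation}
whose degree $m\cdot u+\sum k_{\al,i}$ is at most $d$. The roots are again in
lexicographic order. The vector \eqref{monomial} is zero unless
$u\in\mathcal U$. Distributing the operators among the tensor factors, we find
that it equals
\begin{equation*}
  \sum_{p^1+\dots+p^n=u}\psi_k(p)\,c(p)\,
  f^{(p^1)}v_{R_1}\otimes\dotsm\otimes f^{(p^n)}v_{R_n}.
\end{equation*}
Here the $p^a$ range over $\NN^\Phi$, and
\begin{equation*}
  \psi_k(p)=\prod_\al\sum_\pi\prod_{i=1}^{u_\al}\eta_{\al,\pi(i)}^{k_{\al,i}},
\end{equation*}
where $\eta_{\al,1},\eta_{\al,2},\dotsc$ lists the multiset attached to $\al$,
and $\pi$ runs over the permutations of $[u_\al]$. By Lemma \ref{leading}, the
vector \eqref{monomial} is congruent modulo $T_{<u}$ to the element of $T_u$
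given by the function $\psi_k$. Up to a nonzero scalar, $\psi_k$ is a product
of monomial symmetric polynomials. So the $\psi_k$ with $\sum k_{\al,i}\le d$
span $G_d(u)$.

Now argue by induction on $m\cdot u$. The case $d=E$ of \eqref{window} for the
preceding element of $\mathcal U$ shows that
$T_{<u}\subset F'_{m\cdot u-1}$. Consider a nonzero vector \eqref{monomial}
with exponent $u'\ne u$ and degree at most $m\cdot u+E$. Lemma \ref{choice}
gives $m\cdot u'<m\cdot u$, so the vector lies in $T_{<u}$. This proves
\eqref{window}.

It follows that
\begin{equation*}
  \ch'(z,w)=\sum_{u\in\mathcal U}q^{m\cdot u}\,
  x^{R_1+\dots+R_n-\wt(u)}\,H_u(q;z).
\end{equation*}
The summands occupy disjoint ranges of powers of $q$, namely
$[m\cdot u,m\cdot u+E]$. The theorem now follows from Lemma \ref{aux}.
\end{proof}

\section{Circuits}
\label{circuit sec}

A \textit{circuit} $\Gamma$ on the alphabet $[n]$ is a sequence
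$S_1,\dots,S_s$ of nonempty subsets of $[n]$, each marked as a \textit{source}
or a \textit{sink}, such that every letter of a sink occurs in an earlier
source. If $a$ belongs to the sink $S_l$, let $o(l,a)$ be the index of the last
source before $S_l$ that contains $a$.

A \textit{state} of $\Gamma$ is an array $y=(y^a_l)$, indexed by $l\in[s]$ and
$a\in S_l$, with entries in $\{-1,0,1\}$, such that:
\begin{enumerate}
\item $\sum_{a\in S_l}y^a_l=0$ for every $l$.
\item $y^a_{o(l,a)}\le y^a_l$ for every sink $S_l$ and every $a\in S_l$.
\end{enumerate}
The zero array is a state. For $z\in\Conf_n$, the \textit{moments} are the
functions
\begin{equation*}
  y\mapsto\sum_{a\in S_l}y^a_lz_a\qquad(1\le l\le s)
\end{equation*}
on the set of states. Let $\rk_\Gamma(z)$ be the dimension of their span.

\begin{ex}\label{cube}
Take as letters the eight vertices
$(\varepsilon_1,\varepsilon_2,\varepsilon_3)\in\{\pm1\}^3$ of a cube. Let $S_1$
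be the whole cube, marked as a source, and let the six faces be sinks. Two
opposite faces partition $S_1$, so every inequality in (2) is an equality. A
state is thus a function on the cube whose sum over each face is zero. The
states span the space with basis $\varepsilon_1\varepsilon_2\varepsilon_3$,
$\varepsilon_2\varepsilon_3$, $\varepsilon_1\varepsilon_3$,
$\varepsilon_1\varepsilon_2$. The span of the moments is that of the four
linear forms $y\mapsto\sum\psi yz$, for
$\psi=1,\varepsilon_1,\varepsilon_2,\varepsilon_3$. These forms are independent
for $z=\varepsilon_1\varepsilon_2\varepsilon_3$, hence for generic $z$. For
$z=\varepsilon_1+2\varepsilon_2+4\varepsilon_3$ they all vanish at
$y=\varepsilon_1\varepsilon_2\varepsilon_3$. So $\rk_\Gamma$ is not constant on
$\Conf_8$.
\end{ex}

\begin{prop}\label{realize}
Given finitely many circuits on $[n]$, there is a sequence $R$ of $n$
partitions such that, for each of them, $\rk_\Gamma(z)$ is an integer
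combination of coefficients of the polynomials $H_u(q;z)$, as a function on
$\Conf_n$.
\end{prop}

We construct $R$ for one circuit. Put $N=s(2n+2)$, and divide $[N]$ into $s$
consecutive zones of equal size. The $l$-th zone consists of two positions
$i_l$ and $i_l+1$, followed by a set $C_l$ of $2n$ positions, of which $j_l$ is
the last. Define roots
\begin{equation*}
  \sigma_l=\begin{cases}
    (i_l,i_l+1)&\text{if $S_l$ is a source,}\\
    (i_l+1,j_l)&\text{if $S_l$ is a sink,}
  \end{cases}
\end{equation*}
and for $1\le l<s$ define the \textit{wire}
\begin{equation*}
  W_l=\{(i_l,c)\mid c\in C_{l+1}\}.
\end{equation*}
Let $\Psi$ be the set of all these roots. Each wire is a chain, and any other
element of $\Psi$ compares in the same way with all members of the wire. Apart
from the order within wires, the order on $\Psi$ is generated by
\begin{equation}\label{order}
\begin{gathered}
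  \sigma_l<\sigma_{l+1},\qquad\sigma_l<W_{l+1},\qquad
  W_{l-1}<\sigma_{l+1},\qquad W_{l-1}<W_l,\\
  \sigma_l<W_l\ \text{ if $S_l$ is a source},\qquad
  W_{l-1}<\sigma_l\ \text{ if $S_l$ is a sink}.
\end{gathered}
\end{equation}
Note that $\sigma_l$ is incomparable with $W_{l-1}$ for a source, and with
$W_l$ for a sink.

Fix a letter $a$. Put $\tau_1=0$ and
\begin{equation*}
  \tau_l=\tau_{l-1}+\begin{cases}
    4&\text{if $S_l$ is a source containing $a$,}\\
    2&\text{otherwise.}
  \end{cases}
\end{equation*}
Define $\mu_1\le\dots\le\mu_N$ as follows. Let $\mu_{i_l}=\tau_l$, and let
$\mu_c=\tau_l+2$ for $c\in C_l$. Call $[\mu_i,\mu_j]$ the \textit{window} of
the root $(i,j)$. Choose $\mu_{i_l+1}\in\{\tau_l,\tau_l+2\}$ so that the window
of $\sigma_l$ has length $2$ if $a\in S_l$, and length $0$ otherwise. Finally
let
\begin{equation*}
  R_a=(\mu_N-\mu_1,\mu_N-\mu_2,\dots,0).
\end{equation*}
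For $\la=R_a$ the right side of \eqref{chain} is $\mu_{j_k}-\mu_{i_1}$.

\begin{lem}\label{schedule}
Let $p\in\NN^\Phi$ be supported on $\Psi$, and write $p_l$ for $p_{\sigma_l}$.
\begin{enumerate}
\item Whether $p\in\Pi(R_a)$ depends on the entries along a wire only through
their sum.
\item Suppose that this sum is $2$ for every wire. Then $p\in\Pi(R_a)$ if and
only if $p_l\le2$ for all $l$, $p_l=0$ whenever $a\notin S_l$, and
$p_{o(l,a)}+p_l\le2$ for every sink $S_l$ containing $a$.
\end{enumerate}
\end{lem}
\begin{proof}
All roots of a wire have the same window. So a chain in $\Psi$ that meets a
wire can be enlarged to contain it, without changing the right side of
\eqref{chain}. This gives (1).

For (2), suppose first that $p\in\Pi(R_a)$. The chains $\{\sigma_l\}$ give the
first two conditions. If $o=o(l,a)$, then $\tau_l-\tau_o=2(l-o)$. The chain
$\sigma_o<W_o<\dots<W_{l-1}<\sigma_l$ therefore gives
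\begin{equation*}
  p_o+2(l-o)+p_l\le2(l-o)+2,
\end{equation*}
which is the third condition.

Conversely, assume the three conditions. We assign to each $\al\in\Psi$ a real
interval of length $p_\al$ inside its window, in such a way that for
$\al<\al'$ the interval of $\al$ ends no later than that of $\al'$ begins. This
implies all the inequalities \eqref{chain}. Let $h_l=p_o$, where $S_o$ is the
last source containing $a$ with $o\le l$, and let $h_l=0$ if there is no such
source. Use the intervals
\begin{equation*}
\begin{aligned}
  &[\tau_l,\ \tau_l+p_l]&&\text{for $\sigma_l$, if $S_l$ is a source,}\\
  &[\tau_l+2-p_l,\ \tau_l+2]&&\text{for $\sigma_l$, if $S_l$ is a sink,}\\
  &[\tau_l+h_l,\ \tau_l+h_l+2]&&\text{for $W_l$,}
\end{aligned}
\end{equation*}
the last being divided in order among the roots of $W_l$. They lie in the
required windows, since $0\le h_l\le2$.

We have $\tau_{l-1}+h_{l-1}+2\le\tau_l+h_l$. Indeed, either
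$\tau_l=\tau_{l-1}+4$, or else $\tau_l=\tau_{l-1}+2$ and $h_l=h_{l-1}$. So
$W_{l-1}$ ends by $\tau_l+h_l$, where $W_l$ begins. Both $W_{l-1}$ and
$\sigma_l$ end by $\tau_l+2\le\tau_{l+1}$. This accounts for the first line of
\eqref{order}. The second line holds because $p_l\le h_l$ for a source and
$h_l\le2-p_l$ for a sink.
\end{proof}

The definition of $X_u$ prescribes only the total, over all letters, of the
entries along a wire. To make each letter contribute exactly $2$, we pass to
alternating functions.

\begin{proof}[Proof of Proposition \ref{realize}]
Let $u_{\sigma_l}=|S_l|$, let $u_\al=1$ for every root of every wire, and let
$u_\al=0$ outside $\Psi$. For a wire root $\al$ and $p\in X_u$, exactly one
letter $a$ has $p^a_\al=1$. Put $\eta_\al(p)=z_a$, so that
$P_{\al,k}=\eta_\al^k$. Thus $G_d(u)$ is the image of the space of polynomials
of degree at most $d$ in the variables $\eta_\al$ and $P_{\sigma_l,k}$.

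Split each wire into two halves of $n$ roots, and let $\Sigma$ be the product
of the symmetric groups of all the halves. By Lemma \ref{schedule}(1), $\Sigma$
acts on $X_u$. It permutes the $\eta_\al$ and fixes the $P_{\sigma_l,k}$. So
each isotypic component of $G_d(u)$, for $\Sigma$ or a subgroup, is the image
of the corresponding component of the space of polynomials.

Let $\Sigma'\subset\Sigma$ be a Young subgroup. Form $u'$ from $u$ by moving
all the units in each $\Sigma'$-orbit of wire roots onto one root of that
orbit. Lemma \ref{schedule}(1) identifies $X_u/\Sigma'$ with $X_{u'}$. The
symmetric polynomials in the variables $\eta_\al$ of an orbit are generated by
their power sums. Hence
\begin{equation*}
  G_d(u)^{\Sigma'}\cong G_d(u').
\end{equation*}
By the Jacobi-Trudi identity, the sign character of $\Sigma$ is an integer
combination of the permutation characters of the sets $\Sigma/\Sigma'$.
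Therefore the dimension of the space of alternating functions in $G_d(u)$ is a
fixed integer combination of coefficients of the polynomials $H_{u'}(q;z)$.

Let $\Delta$ be the product over the halves of the Vandermonde determinants in
the $\eta_\al$, and take $d=\deg\Delta+1$. The alternating polynomials of
degree at most $d$ are the products of $\Delta$ with the invariant polynomials
of degree at most $1$. The latter are spanned by $1$, the $P_{\sigma_l,1}$, and
the sums of the $\eta_\al$ over the halves. The function $\Delta$ is nonzero
exactly on the set $X^\circ\subset X_u$ where every letter occurs once in every
half. On $X^\circ$ the sum over a half is the constant $z_1+\dots+z_n$. So the
dimension in question is that of the span of $1$ and the $P_{\sigma_l,1}$, as
functions on $X^\circ$.

For $p\in X^\circ$ and $a\in S_l$, put $y^a_l=p^a_{\sigma_l}-1$ if $S_l$ is a
source, and $y^a_l=1-p^a_{\sigma_l}$ if $S_l$ is a sink. By Lemma
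\ref{schedule}(2), the map $p\mapsto y$ sends $X^\circ$ onto the set of states
of $\Gamma$. Up to a sign and an additive constant, $P_{\sigma_l,1}$ is the
$l$-th moment. The moments vanish at the zero state, so $1$ is not in their
span. The dimension is therefore $1+\rk_\Gamma(z)$. Since $H_0(q;z)=1$, this
proves the proposition for one circuit.

For several circuits, place their zones one after another, translating the
sequences $\mu$ so that the concatenation is weakly increasing. This does not
change any of the sets $X_u$ used above.
\end{proof}

\section{From matrices to circuits}
\label{matrix sec}

A \textit{pencil} is a matrix $A(z)=z_1A_1+\dots+z_nA_n$, where the $A_a$ are
integer matrices of the same size with $A_1+\dots+A_n=0$.

\begin{ex}
The function of Example \ref{running} is $\dim\ker A(z)$ for the pencil
\begin{equation*}
  A(z)=\begin{pmatrix}z_1-z_2&z_2-z_3\\z_2-z_3&z_3-z_1\end{pmatrix},
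\end{equation*}
whose determinant is $-(z_2-z_1)^2(\zeta_3^2-\zeta_3+1)$.
\end{ex}

\begin{prop}\label{pencil}
For every pencil $A$ there are $n'\ge n$, a circuit $\Gamma$ on $[n']$, and an
integer $c$, such that
\begin{equation*}
  \rk_\Gamma(z)=c-\dim\ker A(z_1,\dots,z_n)\qquad
  \text{for all $z\in\Conf_{n'}$.}
\end{equation*}
\end{prop}

The idea is that the letter $a$ carries a multiple of the vector $(1,z_a)$. Two
new letters together can carry any vector of $\C^2$, wherever their points are
placed.

\begin{proof}
Let $A$ have $k$ columns. Consider the following system of linear equations in
unknowns $\xi_{i,a}$, $\xi'_{i,a}$, and $\theta_{i,a}$, where $i\in[k]$ and
$a\in[n]$:
\begin{align}
  \xi'_{i,a}-\xi_{i,a}&=0&&\text{for all $i$ and $a$,}\label{E1}\\
  \xi_{i,a}-\xi_{i,1}+3\theta_{i,a}&=0&&\text{for all $i$ and $a$,}\label{E2}\\
  \sum_{i,a}(A_a)_{ji}\,\xi_{i,a}&=0&&\text{for each nonzero row $j$ of $A$.}
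  \label{E3}
\end{align}
Whenever a term $b\xi$ has $|b|>1$, replace it by $\pm$ the sum of $|b|$ new
unknowns, and add equations saying that each of these equals $\xi$. All nonzero
coefficients are now $\pm1$. Each primed unknown occurs in just one equation,
of type \eqref{E1}.

For each unknown $\xi$ choose two sets of letters $B(\xi)$ and $B(-\xi)$. Let
$B(\xi'_{i,a})=\{a\}$. Let every other set $B(\pm\xi)$ consist of two new
letters that belong to no other such set. The circuit has a source
$B(\xi)\cup B(-\xi)$ for each unknown $\xi$. For each equation
$\sum\varepsilon_\xi\xi=0$, where $\varepsilon_\xi=\pm1$, it has the two sinks
\begin{equation*}
  \bigcup_\xi B(\varepsilon_\xi\xi)\qquad\text{and}\qquad
  \bigcup_\xi B(-\varepsilon_\xi\xi).
\end{equation*}
List the sources of the unprimed unknowns first. Then, for each $(i,a)$ in
turn, list the source of $\xi'_{i,a}$ followed by the two sinks of its
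equation. List the remaining sinks last. With this order, if a letter occurs in
a sink as a member of $B(\pm\xi)$, then the last earlier source containing it
is the source of $\xi$.

We first determine the states. Given an array $y$, define the \textit{total}
and the \textit{moment} of $\pm\xi$ to be
\begin{equation*}
  \sum_{a\in B(\pm\xi)}y^a_l\qquad\text{and}\qquad
  \sum_{a\in B(\pm\xi)}y^a_lz_a,
\end{equation*}
where $S_l$ is the source of $\xi$. In a state the totals of $\xi$ and $-\xi$
are opposite. Adding the inequalities (2) over the first sink of an equation
shows that its left side, evaluated at the totals, is at most $0$. The second
sink shows that it is at least $0$. Hence the totals solve the system, and
every entry in a sink equals the corresponding entry in a source. Conversely,
any array with entries in $\{-1,0,1\}$ and with these properties is a state.

The total of $\xi'_{i,a}$ is a single entry, so by \eqref{E1} the total of
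$\xi_{i,a}$ lies in $\{-1,0,1\}$. By \eqref{E2} it is congruent modulo $3$ to
the total of $\xi_{i,1}$, and so equal to it. Thus there is a vector
$\mathbf e=(e_1,\dots,e_k)$ such that
\begin{equation}\label{totals}
  \text{$\xi_{i,a}$ and $\xi'_{i,a}$ have total $e_i$, and $\theta_{i,a}$ has
  total $0$.}
\end{equation}
Every $\mathbf e\in\{-1,0,1\}^k$ occurs, because \eqref{E3} then follows from
$\sum_aA_a=0$. When $\mathbf e=0$, each set $B(\pm\xi)$ with two letters may
independently carry the entries $(0,0)$ or $(1,-1)$.

It follows that the linear span $D$ of the states has the following
description. It consists of all complex arrays in which the sinks repeat the
sources, the totals of $\xi$ and $-\xi$ are opposite, and the totals form the
solution given by \eqref{totals} for some $\mathbf e\in\C^k$. This space does
not depend on $z$.

Let $D_z\subset D$ be the subspace on which all the moments of the circuit
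vanish, so that $\rk_\Gamma(z)=\dim D-\dim D_z$. An array in $D$ lies in $D_z$
exactly when the moments of $\xi$ and $-\xi$ are opposite and the moments of
the unknowns solve the system. The two entries on a set $B(\pm\xi)$ with two
letters correspond bijectively to its total and its moment, since the two
points are distinct. The moment of $\xi'_{i,a}$ is $z_ae_i$. So $D_z$ is
isomorphic to the space of pairs consisting of a vector $\mathbf e\in\C^k$ and
a complex solution of the system with $\xi'_{i,a}=z_ae_i$.

In such a solution, \eqref{E1} and \eqref{E2} give $\xi_{i,a}=z_ae_i$ and
$\theta_{i,a}=(z_1-z_a)e_i/3$, and they put no condition on $\mathbf e$. The
equations \eqref{E3} say that $A(z)\mathbf e=0$. Hence $D_z\cong\ker A(z)$, and
we may take $c=\dim D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The indicator function of a set \eqref{closed} is the dimension of the kernel
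of a pencil. To see this, let $d$ bound the degrees of the polynomials
$P_j=\sum_\nu c_{j,\nu}\zeta^\nu$. Take a coordinate $e(\zeta^\nu)$ for each
monomial of degree at most $d$, and impose the equations
\begin{align*}
  (z_2-z_1)\,e(\zeta_a\zeta^\nu)&=(z_a-z_1)\,e(\zeta^\nu)
    &&\text{for $|\nu|<d$ and $3\le a\le n$,}\\
  (z_2-z_1)\sum_\nu c_{j,\nu}\,e(\zeta^\nu)&=0&&\text{for all $j$.}
\end{align*}
Their matrix is a pencil. The first equations say that
$e(\zeta^\nu)=\zeta^\nu e(1)$. So the kernel has dimension $1$ if all the
$P_j(\zeta)$ vanish, and dimension $0$ otherwise.

By Proposition \ref{pencil}, a definable function $\varphi$ is therefore a
constant plus an integer combination of functions $\rk_\Gamma$, for finitely
many circuits. Regard these as circuits on a common alphabet. Proposition
\ref{realize} expresses $\varphi$ in terms of the coefficients of the
$H_u(q;z)$ for a single sequence of partitions. Theorem \ref{reduction} gives an
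extension $R$ of that sequence for which $\varphi(z_1,\dots,z_n)$ belongs to
$\FF(R)$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{leading}]
Let $\gamma=\prod_\al\exp(y_\al f_\al)$, with the factors in lexicographic
order, where the $y_\al$ are variables. As a matrix,
$\gamma=1+\sum_{i<j}y_{ij}E_{ji}$. In $V_\la$ we have
\begin{equation}\label{expand}
  \gamma v_\la=\sum_{p\in\NN^\Phi}y^pf^{(p)}v_\la.
\end{equation}
Call $m\cdot p$ the order of the monomial $y^p$.

Consider the minor of $\gamma$ with column set $[k]$ and row set $I$. Its terms
correspond to the bijections $\pi:[k]\rightarrow I$ with $\pi(i)\ge i$. The
monomial of $\pi$ is the product of the $y_{i,\pi(i)}$ with $\pi(i)>i$, and
distinct bijections give distinct monomials. Suppose that $\pi$ has least
order. It cannot use two roots $(i,j)$ and $(i',j')$ with $i<i'\le j<j'$, since
exchanging $\pi(i)$ and $\pi(i')$ would lower the order by \eqref{strict}. If
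it used a root $(i,j)$ with $j\le k$, then $\pi(j)>j$, and $(i,j)$ and
$(j,\pi(j))$ would be such a pair. So all its roots satisfy $i\le k<j$, and
they form an antichain. This antichain is the nested matching of
$[k]\setminus I$ with $I\setminus[k]$. Thus the minor has a unique term of
least order. As $I$ varies, the exponents of these terms run over
$\Pi(\omega_k)$.

Embed $V_\la$ in the tensor product of the modules $V_{\omega_k}$ belonging to
the columns of $\la$. This shows that a product of such minors, one for each
column, is of the form $\beta(\gamma v_\la)$ with $\beta\in V_\la^*$. By the
second part of Theorem \ref{FFL thm}, for each $p\in\Pi(\la)$ there is then a
weight vector $\beta_p\in V_\la^*$ such that
\begin{equation*}
  \beta_p(\gamma v_\la)=y^p+\text{terms of greater order}.
\end{equation*}
The $\beta_p$ are linearly independent. By the first part of Theorem
\ref{FFL thm} they form a basis of $V_\la^*$. Let $\{b_p\}$ be the dual basis.
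By \eqref{expand}, the coefficient of $b_{p'}$ in $f^{(p)}v_\la$ is the
coefficient of $y^p$ in $\beta_{p'}(\gamma v_\la)$. It is $1$ if $p'=p$, and
otherwise it vanishes unless $m\cdot p'<m\cdot p$.
\end{proof}

\end{document}
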